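\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\Cr{{\mathbb C}}
\def\Er{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\Rr{{\mathbb R}}
\def\Zr{{\mathbb Z}}
\def\one{{\mathbf 1}}
\def\ep{\varepsilon}
\def\wt{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Weak mod-$\varphi$ convergence]{Weak mod-$\varphi$ convergence and
local limit theorems for the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the local limit theorem of Delbaen, Kowalski and Nikeghbali by
replacing $e^{i\xi\cdot X}$ with an approximate solution of the differential
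equation that defines it. The resulting condition is necessary and sufficient
for the uniform local limit theorem, and it can be checked without knowing the
characteristic function. The method proves their conjectured local limit theorem
for $\log\zeta(1/2+it)$ at scales tending to infinity arbitrarily slowly, and at
fixed scale just to the right of the critical line. It also gives the error term
$O((\log\log T)^{-1/2})$ in Selberg's central limit theorem, and Radziwi\l\l's
conjecture on its moderate deviations.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{DKN}, Delbaen, Kowalski and Nikeghbali considered random vectors
$X_n\in\Rr^d$ and matrices $A_n$ such that $A_n^{-1}X_n$ converges in law to a
measure with density $h$. Their main theorem \cite[Th.~4]{DKN}, which extends
\cite{KN}, states that
\begin{equation}\label{eq-dkn}
|\det A_n|\,\Pr[X_n\in B]\longrightarrow h(0)\,m(B)
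\end{equation}
for bounded Jordan-measurable sets $B$, where $m$ is Lebesgue measure. The
hypothesis, called \emph{mod-$\varphi$ convergence}, is an integrability condition
on the characteristic functions of the $X_n$. Dal Borgo, M\'eliot and Nikeghbali
\cite{DMN} later treated a range of scales, under quantitative assumptions on the
same functions. For $\log\zeta(1/2+it)$ the necessary bounds are not known, and
(\ref{eq-dkn}) is stated in that case as \cite[Conj.~1]{DKN}.

We introduce here a weaker hypothesis, in which $e^{i\xi\cdot X_n}$ may be
replaced by another random function whose correlations can be computed. Our main
result, Theorem~\ref{th-main}, shows that this hypothesis is equivalent to the
uniform version of (\ref{eq-dkn}). It strictly contains \cite[Th.~4]{DKN}, and it
rests on an inequality (Theorem~\ref{th-smoothing}) which also gives error terms.

We state first the consequences for the zeta function. The Riemann Hypothesis is
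not used anywhere. Let $t$ be uniform on $[T,2T]$, with law $\Pr_T$. Let $\nu_L$
be the gaussian measure on $\Cr$ with density $(\pi L)^{-1}e^{-|z|^2/L}$, and let
$N(\partial B)$ be the number of squares of the unit grid which meet the boundary
of $B$.

\begin{theo}[Local limit theorem on the critical line]\label{th-line}
There is an absolute constant $c>0$ with the following property. Let $T$ be large
and $L=\log\log T$. For every non-empty Borel set
$B\subset\{z : |z|\le cL,\ \Re z\ge -(cL)^{2/3}\}$, we have
$$
\Pr_T[\log\zeta(\tfrac12+it)\in B]=\nu_L(B)
+O\Bigl(\frac{N(\partial B)}{L}\,\sup_{z\in B}e^{-|z|^2/L}\Bigr)
$$
with an absolute implied constant. In particular, if $B$ is a fixed bounded
Jordan-measurable set, $\tau=\tau(T)\to\infty$ and $\tau=o(\sqrt L)$, then
\begin{equation}\label{eq-meso}
\lim_{T\to\infty}\frac{\log\log T}{2\tau^2}\,
\Pr_T[\log\zeta(\tfrac12+it)\in\tau B]=\frac{m(B)}{2\pi}.
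\end{equation}
\end{theo}

The proof is in Section~\ref{sec-line}. The conjecture of \cite{DKN} is
(\ref{eq-meso}) with $\tau=1$. \emph{We do not prove that case}, nor its
consequence that the values $\zeta(1/2+it)$ are dense in $\Cr$. For a fixed
bounded set $B$, Theorem~\ref{th-line} gives an upper bound of the conjectured
order $1/L$. It gives a lower bound of that order as soon as $B$ contains a disc
whose radius is a large absolute constant. The exact asymptotic formula at fixed
scale holds once we move away from the line by an unbounded number of mean
spacings of zeros.

\begin{theo}[Local limit theorem near the critical line]\label{th-near}
Suppose that $\sigma=\sigma(T)\to1/2$ and $(\sigma-1/2)\log T\to+\infty$, and put
$L=-\log(\sigma-1/2)$. For every bounded Jordan-measurable $B\subset\Cr$ we have,
uniformly in $z\in\Cr$,
$$
\frac L2\,\Pr_T[\log\zeta(\sigma+it)\in z+B]
=e^{-|z|^2/L}\,\frac{m(B)}{2\pi}+o(1).
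$$
\end{theo}

We deduce this from Theorem~\ref{th-main} in Section~\ref{sec-near}. By adding up
local estimates we also obtain global ones (Section~\ref{sec-rate}).

\begin{cor}[Rate of convergence and moderate deviations]\label{cor-rate}
Let $L=\log\log T$.
\begin{enumerate}
\item Uniformly over convex Borel sets $B\subset\Cr$,
$$
\Pr_T[\log\zeta(\tfrac12+it)\in B]=\nu_L(B)+O(L^{-1/2}).
$$
\item Uniformly for $0\le V\le cL$,
$$
\Pr_T[\log|\zeta(\tfrac12+it)|\ge V]
=\Bigl(1+O\Bigl(\frac1{\sqrt L}+\frac VL\Bigr)\Bigr)
\int_V^\infty e^{-u^2/L}\frac{du}{\sqrt{\pi L}},
$$
and the same holds for $\pm\Im\log\zeta(\frac12+it)$.
\end{enumerate}
\end{cor}

The error terms of Selberg and Tsang \cite{Se1,Ts} in the central limit theorem
are $O(L^{-1/2}\log^2L)$ for the real part and $O(L^{-1/2}\log L)$ for the
imaginary part. An error of this size exceeds the probability in (\ref{eq-meso})
unless $\tau$ is larger than $L^{1/4}$. Near the line, with
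$\psi=(\sigma-1/2)\log T$, Lee \cite{Lee} bounds the discrepancy with the random
Euler product by $O(\psi^{-1/2}\log\log T)$. This is small enough for a local
limit theorem only when $\psi/(\log\log T)^4\to\infty$.

Radziwi\l\l\ \cite{Ra} proved the gaussian tail asymptotic for
$V\ll L^{3/5-\ep}$ (see also \cite{IL}) and conjectured it for all $V=o(L)$
\cite[Conj.~1]{Ra}. Part (2) of the corollary proves this conjecture. The
asymptotic is expected to fail for $V\asymp L$, where bounds of the right order
are given in \cite{AB,AC}. Tails of the argument are studied in the recent
preprint \cite{Hu}, with which the last assertion of (2) may overlap.

Several ingredients have earlier sources. Dirichlet polynomials which imitate a
function of a sum over primes are used as weights in \cite{ABR,AB}. Describing a
character by its differential equation recalls the Stein--Tikhomirov method. Our
treatment of the zeros follows Selberg \cite{Se1,Se2}, with the difference that
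all estimates must hold under an arbitrary short weight.

\medskip
\textbf{Notation and preliminaries.}
We write $\br x=1+|x|$, $u^\pm=\max(\pm u,0)$ and
$\hat g(\xi)=\int e^{i\xi\cdot x}g(x)\,dx$. The scalar product is extended
bilinearly to complex vectors. Values of $\log\zeta$ are viewed as points of
$\Rr^2$. In $\Rr^d$, $N(\partial B)$ counts cubes of the unit grid.
Jordan-measurable sets are Borel sets with $m(\partial B)=0$. We let $\mathcal G$
be the space of Schwartz functions whose Fourier transform has compact support.
The letter $C$ denotes a constant which may change from line to line. The branch
of $\log\zeta(\sigma+it)$ is obtained by horizontal continuation from $+\infty$.
Non-trivial zeros $\rho=\beta+i\gamma$ are counted with multiplicity, and we
discard the countably many $t$ which are ordinates of zeros.

\section{Weak mod-$\varphi$ convergence}

\subsection{Definition}

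Let $\mu$ be a probability measure on $\Rr^d$ with a bounded density $h$ and
characteristic function $\varphi$. Let $X_n$ be random vectors with characteristic
functions $\varphi_n$. Let $A_n\in\mathrm{GL}_d(\Rr)$ be such that
$\Sigma_n=A_n^{-1}\to0$, and put $D_n=|\det A_n|$. Mod-$\varphi$ convergence in
the sense of \cite{DKN} consists of three conditions: ({\bf H1}) $\varphi$ is
integrable; ({\bf H2}) $\Sigma_nX_n$ converges in law to $\mu$; ({\bf H3}) for
each $k$,
$$
\lim_{a\to\infty}\ \sup_n\int_{|u|\ge a,\ |\Sigma_n^*u|\le k}
|\varphi_n(\Sigma_n^*u)|\,du=0.
$$

A \emph{pseudo-character} for a random vector $X$ is a random smooth function
$\chi\colon\Rr^d\to\Cr$, defined on the same probability space, with $\chi(0)=1$.
For any smooth $\chi$ and any $g\in\mathcal G$, put
$$
\nabla_j\chi=\frac{\partial\chi}{\partial\xi_j}-iX^{(j)}\chi,\qquad
\chi[g](x)=\frac1{(2\pi)^d}\int\hat g(\xi)\chi(\xi)e^{-i\xi\cdot x}\,d\xi,
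$$
where $X^{(j)}$ is the $j$-th coordinate of $X$. The \emph{exact character}
$\chi(\xi)=e^{i\xi\cdot X}$ satisfies $\nabla_j\chi=0$ and $\chi[g](x)=g(x-X)$.

\begin{defi}[Weak mod-$\varphi$ convergence]
The sequence $(X_n)$ converges \emph{weakly mod-$\varphi$} if there are
pseudo-characters $\chi_n$ for $X_n$ such that, for every $g\in\mathcal G$ and
uniformly in $x\in\Rr^d$:
\begin{itemize}
\item{\bf W1.} $D_n\,\Er|\chi_n[g](x)|^2=h(\Sigma_nx)\|g\|_2^2+o(1)$;
\item{\bf W2.} $D_n\,\Er|(\nabla^\alpha\chi_n)[g](x)|^2=o(1)$ for all
multi-indices with $1\le|\alpha|\le2d+2$.
\end{itemize}
\end{defi}

\begin{rem}
The vector $X_n$ does not occur in {\bf W1}, and it occurs in {\bf W2} only
through polynomials of bounded degree. This is why the definition applies to
variables which are known only through their moments.
\end{rem}

\subsection{Local limit theorem}

\begin{theo}[Local limit theorem for weak mod-$\varphi$ convergence]
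\label{th-main}
The sequence $(X_n)$ converges weakly mod-$\varphi$ if and only if, for every
bounded Jordan-measurable set $B\subset\Rr^d$,
\begin{equation}\label{eq-llt}
\lim_{n\to\infty}\ \sup_{x\in\Rr^d}
\bigl|D_n\,\Pr[X_n\in x+B]-h(\Sigma_nx)\,m(B)\bigr|=0.
\end{equation}
\end{theo}

Necessity is easy, and the useful direction is sufficiency. It depends on a
smoothing inequality in which the kernel is random, may depend on $X$, and need
not be positive.

\begin{theo}[Smoothing by a random kernel]\label{th-smoothing}
Let $X$ be a random vector in $\Rr^d$, and let $K$ be a jointly measurable random
integrable function with $\int K(y)\,dy=1$. Suppose that a measurable function
$\Omega>0$ satisfies
\begin{equation}\label{eq-hyp}
\Er\Bigl[|K(y)|^2\br{X-y}^{4d+4}
\Bigl(\frac1{\Omega(y)}+\frac1{\Omega(X)}\Bigr)\Bigr]\le1
\qquad\text{for all }y\in\Rr^d.
\end{equation}
Then, for every non-empty bounded Borel set $B$,
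$$
\Bigl|\Pr[X\in B]-\Er\Bigl|\int_BK(y)\,dy\Bigr|^2\Bigr|
\ll_d N(\partial B)\,\sup_B\Omega .
$$
\end{theo}

\begin{proof}
Put $q=d+1$, $\delta(x)=\operatorname{dist}(x,\partial B)$, $W=\int_BK$ and
$J(E)=\int_E|K(y)|^2\br{X-y}^{3q}dy$. If $X\notin B$, every $y\in B$ satisfies
$|y-X|\ge\delta(X)$, so the Cauchy--Schwarz inequality gives
$|W|^2\ll\br{\delta(X)}^{-2q}J(B)$. If $X\in B$, the same argument for the
complement gives
$$
\bigl|1-|W|^2\bigr|\le|1-W|(1+|W|)\le2\int_{B^c}|K|\int_{\Rr^d}|K|
\ll\br{\delta(X)}^{-q}J(\Rr^d).
$$
Since $\br{\delta(y)}\le\br{\delta(X)}\br{X-y}$, in both cases
$$
\bigl|\one_B(X)-|W|^2\bigr|\ll
\int\br{\delta(y)}^{-q}|K(y)|^2\br{X-y}^{4q}\bigl(\one_B(y)+\one_B(X)\bigr)dy.
$$
Now use $\one_B\le(\sup_B\Omega)/\Omega$, take expectations and apply
(\ref{eq-hyp}). It remains to note that
$\int\br{\delta(y)}^{-q}dy\ll N(\partial B)$. This holds because
$\br{\delta(y)}^{-q}\ll\sum_a\br{y-a}^{-q}$, where $a$ runs over the centres of
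the cubes which meet $\partial B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Assume {\bf W1} and {\bf W2}. Fix $g_1\in\mathcal G$ with integral $1$. For
$\ep>0$ let $g_\ep(x)=\ep^{-d}g_1(x/\ep)$ and $K=\chi_n[g_\ep]$. This is a random
Schwartz function with integral $\hat g_\ep(0)\chi_n(0)=1$. Integration by parts
gives, for any smooth $\chi$,
$$
(y_j-X^{(j)})\,\chi[g](y)=\chi[x_jg](y)-i(\nabla_j\chi)[g](y).
$$
Hence $(y-X_n)^\alpha K(y)$ is the sum of $\chi_n[x^\alpha g_\ep](y)$ and of
finitely many terms $(\nabla^{\alpha'}\chi_n)[g](y)$, with
$1\le|\alpha'|\le|\alpha|$ and with $g\in\mathcal G$ independent of $n$. We apply
{\bf W1} and {\bf W2} for $|\alpha|\le2d+2$. For $n\ge n_0(\ep)$ and all $y$, this
yields
$$
D_n\,\Er\bigl[|K(y)|^2\br{(X_n-y)/\ep}^{4d+4}\bigr]\le C\ep^{-d},
$$
where $C$ does not depend on $\ep$.

Theorem~\ref{th-smoothing} therefore applies to $X_n/\ep$, the kernel
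$\ep^dK(\ep y)$, the constant function $\Omega=2C\ep^d/D_n$ and the set
$(x+B)/\ep$. We have $\int_{x+B}K=\chi_n[g_\ep*\one_{-B}](x)$ and
$g_\ep*\one_{-B}\in\mathcal G$. Using {\bf W1} again, we get
$$
\limsup_n\,\sup_x\bigl|D_n\Pr[X_n\in x+B]
-h(\Sigma_nx)\|g_\ep*\one_{-B}\|_2^2\bigr|
\ll m\{y:\operatorname{dist}(y,\partial B)\le\ep\sqrt d\}.
$$
As $\ep\to0$, the right side tends to $0$ and
$\|g_\ep*\one_{-B}\|_2^2\to m(B)$. This proves (\ref{eq-llt}).

Conversely, assume (\ref{eq-llt}) and take the exact characters. Then {\bf W2} is
trivial, and {\bf W1} concerns $D_n\Er|g(x-X_n)|^2$. By (\ref{eq-llt}), for large
$n$ the vector $X_n$ falls in any given unit cube with probability $O(1/D_n)$.
Since $g$ is continuous and decays rapidly, we may replace $|g|^2$ by a finite
combination of indicator functions of cubes, with an arbitrarily small error,
uniformly in $x$. For such a function the claim follows from (\ref{eq-llt}).
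\end{proof}

\subsection{Conditions ensuring weak mod-$\varphi$ convergence}

\begin{prop}\label{pr-fourier}
Suppose that $h$ is uniformly continuous. Then {\bf W1} holds if, for every $k$,
\begin{equation}\label{eq-gram}
D_n\iint_{|\xi|,|\xi'|\le k}
\bigl|\Er[\chi_n(\xi)\overline{\chi_n(\xi')}]-\varphi(A_n^*(\xi-\xi'))\bigr|
\,d\xi\,d\xi'\longrightarrow0.
\end{equation}
In particular, mod-$\varphi$ convergence implies weak mod-$\varphi$ convergence.
\end{prop}

\begin{proof}
Let $Y$ have law $\mu$. Expanding the square and using (\ref{eq-gram}), we see
that $D_n\Er|\chi_n[g](x)|^2$ differs by $o(1)$, uniformly in $x$, from
$$
D_n\Er|g(x-A_nY)|^2=\int|g(u)|^2h(\Sigma_n(x-u))\,du
=h(\Sigma_nx)\|g\|_2^2+o(1).
$$
Under {\bf H1} the density can be taken bounded and uniformly continuous. For the
exact characters, the left side of (\ref{eq-gram}) is
$\ll_k\int_{|\Sigma_n^*u|\le2k}|\varphi_n(\Sigma_n^*u)-\varphi(u)|\,du$. This
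tends to $0$ by {\bf H1}, {\bf H2} and {\bf H3}.
\end{proof}

\begin{rem}
The implication is strict. If $Y$ is a real variable with a continuous compactly
supported density whose Fourier transform is not integrable, then $X_n=nY$
satisfies (\ref{eq-llt}) but not {\bf H1}. If $X_n/n$ has density proportional to
$e^{-y^2/2}(1+n^{-1/4}\cos(ny^2))$, then (\ref{eq-llt}), {\bf H1} and {\bf H2}
hold. Here {\bf H3} fails, since $\int_{n/2}^n|\varphi_n(u/n)|\,du\asymp n^{1/4}$.
\end{rem}

\section{Applications}

From now on $T$ is large, $\ell=\log T$, $1/2\le\sigma\le1$ and
$X=\log\zeta(\sigma+it)$. We put $L=\log\min(\ell,(\sigma-1/2)^{-1})$, so that
$\sum_{p\le T}p^{-2\sigma}=L+O(1)$. For $U\ge1$ let
$\ep_p(U)=\min(1,U\ell^{-1}\log p)$. Splitting at $\log p=\ell/U$ and using
Mertens' estimates, we have
\begin{equation}\label{eq-mertens}
\sum_{p\le T}\frac{\ep_p(U)}p\ll\log2U,\qquad
\sum_{p\le T}\frac{\ep_p(U)^2}{p\log p}\ll\frac U\ell .
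\end{equation}
We also fix a smooth even function $w$, equal to $1$ on $[-1,1]$, supported in
$[-1.1,1.1]$ and non-increasing on $[0,\infty)$, such that
\begin{equation}\label{eq-w}
w(y)=\int\kappa(u)e^{-iuy}\,du,\qquad\kappa(u)\ll\exp(-|u|^{2/3}).
\end{equation}
One obtains it by convolving an indicator function with a Gevrey bump function.

\subsection{Short polynomials}

Let $(z_p)_{p\le T}$ be independent and uniform on the unit circle. Consider a
finite sum $Q(t)=\sum_ra_rr^{-it}$ over distinct rationals $r=n_1/n_2$, with
$1\le n_j\le M_j\le T$. We write $\wt Q$ for the random variable obtained by
replacing each $p^{-it}$ by $z_p$, and $\|Q\|^2=\sum|a_r|^2=\Er|\wt Q|^2$. The
numbers $\log r$ are at least $(M_1M_2)^{-1}$ apart. So the mean value theorem of
\cite{MV} gives, for any interval $\mathcal I$,
\begin{equation}\label{eq-mvt}
\int_{\mathcal I}|Q(t)|^2dt=\bigl(|\mathcal I|+O(M_1M_2)\bigr)\|Q\|^2 .
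\end{equation}
We call $Q$ \emph{short} if one can take $M_1=M_2=T^{1/10}$. Translation in $t$
preserves shortness and the norm. For short $Q\ne0$, let $\Pr_Q$ be the measure
$\|Q\|^{-2}|Q(t)|^2\,d\Pr_T$. Its mass is at most $2$.

The next lemma limits the amount by which a short weight can bias a sum over
primes.

\begin{lemma}\label{lm-res}
Let $U\ge1$, and for $p\le T$ let $g_p$ be a continuous function on the circle,
with mean zero and $\|g_p\|_\infty\ll p^{-1/2}\ep_p(U)$. Then, for every short $Q$,
$$
\Er\Bigl[|\wt Q|^2\exp\Bigl|\sum_{p\le T}g_p(z_p)\Bigr|\Bigr]
\ll e^{C\sqrt U}\|Q\|^2 ,
$$
with constants depending only on the one in the hypothesis.
\end{lemma}

\begin{proof}
Since $e^{|z|}\le\sum_{\pm,\pm}e^{\pm\Re z\pm\Im z}$, we may assume that the $g_p$
are real and drop the absolute value. Put $\eta_p=p^{-1/2}\ep_p(U)$ and
$b_p=\ep_p(\sqrt U)$. Let $\Pi$ be the orthogonal projection onto the functions of
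mean zero on the circle. The function $e^{g_p}-1$ is $O(\eta_p)$, and its mean is
$O(\eta_p^2)$. So for $F$ in $L^2$ of the circle,
$$
\int e^{g_p}|F|^2\le(1+C\eta_p^2)\|F\|_2^2+C\eta_p\|F\|_2\|\Pi F\|_2
\le\Bigl(1+\frac{C'\eta_p^2}{b_p}\Bigr)
\bigl(\|F\|_2^2+b_p\|\Pi F\|_2^2\bigr).
$$
Inequalities between positive operators are preserved by tensor products. The
expectation is therefore at most
$$
\exp\Bigl(C'\sum_p\frac{\eta_p^2}{b_p}\Bigr)
\sum_{r=n_1/n_2}|a_r|^2\prod_{p\mid n_1n_2}(1+b_p),
$$
the fractions being in lowest terms. The product is at most $e^{\sqrt U}$ because
$n_1n_2\le T$. Finally $b_p^{-1}\le1+\ell/(\sqrt U\log p)$, so
$\sum\eta_p^2/b_p\ll\sqrt U$ by (\ref{eq-mertens}).
\end{proof}

For an integer $v\ge1$, put $\lambda_v=\max(\ell/(1000v),1/4)$,
$x_v=e^{\lambda_v}$ and
$$
S_v=S_v(\sigma+it)=\sum_{n\ge2}\frac{\Lambda(n)}{n^{\sigma+it}\log n}
\min\Bigl(1,\Bigl(2-\frac{\log n}{\lambda_v}\Bigr)^+\Bigr).
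$$
This sum is zero if $\lambda_v=1/4$. In all cases its $v$-th power has length at
most $T^{1/500}$, and $\ell/\lambda_v\le1000v$. We need the following weighted
form of Selberg's approximation. It is proved in Appendix~A.

\begin{theo}[Approximation under every short weight]\label{th-approx}
For each integer $v\ge1$ there is a set $\mathcal E_v\subset[T,2T]$ such that
$\Pr_Q[\mathcal E_v]\ll e^{-v}$ for every short $Q\neq 0$, and such that for
$t\in[T,2T]\setminus\mathcal E_v$,
$$
X=S_v-R_v+O(v\,x_v^{1/2-\sigma}),\qquad0\le R_v\ll v^2 .
$$
Moreover $R_v=0$ if $\sigma\ge1/2+2/\lambda_v$. The implied constants are absolute.
\end{theo}

\subsection{A pseudo-character for the zeta function}

For $\xi\in\Cr^2$ let $a_\pm(\xi)=(i\xi_1\pm\xi_2)/2$. Then
$i\xi\cdot z=a_+(\xi)z+a_-(\xi)\bar z$ for $z\in\Cr=\Rr^2$, and
$a_+(\xi)a_-(\xi)=-\xi\cdot\xi/4$. Let $d_a(n)$ be the Dirichlet coefficients of
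$\zeta^a$, and define
$$
M_a(t)=\sum_{n\ge1}\frac{d_a(n)}{n^{\sigma+it}}\,w\Bigl(\frac{20\log n}\ell\Bigr),
\qquad\chi(\xi)=M_{a_+(\xi)}(t)\,M_{a_-(\xi)}(-t).
$$
Then $\chi(\xi)$ is short, with $n_1,n_2\le T^{0.055}$, and its coefficients are
polynomials in $\xi$. We have $\chi(0)=1$, and
$\overline{\chi(\xi)}=\chi(-\xi)$ for real $\xi$.

\begin{lemma}\label{lm-model}
For $\xi,\xi',\xi''\in\Cr^2$ and $\eta=\xi+\xi'+\xi''$, define the entire function
$\Phi_v$ by
\begin{equation}\label{eq-phi}
\Er\bigl[\wt\chi(\xi)\wt\chi(\xi')e^{i\xi''\cdot\wt S_v}\bigr]
=e^{-L\eta\cdot\eta/4}\,\Phi_v(\xi,\xi',\xi'').
\end{equation}
\begin{enumerate}
\item We have $|\Phi_v|\le\exp(CR^3+C\log^32v)$, where
$R=1+|\xi|+|\xi'|+|\xi''|$ and $C$ is absolute.
\item Under the hypotheses of Theorem~\ref{th-near},
$\Phi_1(\xi,\xi',\xi'')-\Phi_1(0,0,\eta)\to0$ locally uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
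By (\ref{eq-w}),
$\wt M_a=\int\kappa(u)\prod_{p\le T}(1-z_pp^{-\sigma-20iu/\ell})^{-a}\,du$. Using
this for the four factors, we write the left side of (\ref{eq-phi}) as
$$
\int_{\Rr^4}\prod_{p\le T}\Er\bigl[e^{F_p(z_p)}\bigr]\prod_{j=1}^4\kappa(u_j)\,du_j .
$$
Here $F_p$ has mean zero and, with $U=v+\sum|u_j|$,
$$
F_p(z)=p^{-\sigma}(\alpha_p^+z+\alpha_p^-\bar z)+O(R/p),\qquad
\alpha_p^\pm=a_\pm(\eta)+O(R\,\ep_p(U)).
$$
Put $\phi_p=\Er[e^{F_p(z_p)}]\exp(p^{-2\sigma}\eta\cdot\eta/4)$. For $p>R^2$,
Taylor's formula gives
$\Er[e^{F_p}]=1+\alpha_p^+\alpha_p^-p^{-2\sigma}+O(R^3p^{-3/2})$, and so
\begin{equation}\label{eq-factor}
\phi_p=1+O\bigl(R^3p^{-3/2}+R^2p^{-2\sigma}\ep_p(U)\bigr).
\end{equation}
For $p\le R^2$ we have trivially
$|\phi_p|\le\exp(C(Rp^{-1/2}+R^2p^{-1}))\le\exp(2CR^3p^{-3/2})$. By
(\ref{eq-mertens}),
$$
\prod_{p\le T}|\phi_p|\le\exp(CR^3+CR^2\log2U)\le\exp(2CR^3+C\log^32U).
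$$
This is integrable against $\prod|\kappa(u_j)|$. Since
$\sum_{p\le T}p^{-2\sigma}=L+O(1)$, we obtain (1).

For (2), fix $\xi,\xi',\xi''$ and the $u_j$. For each $p$, the factor $\phi_p$ has
a limit as $T\to\infty$ which depends only on $p$ and $\eta$. Also
$\sum_pp^{-2\sigma}\ep_p(U)\ll U/((\sigma-1/2)\ell)\to0$. By (\ref{eq-factor}),
the product $\prod\phi_p$ has a limit depending only on $\eta$. By dominated
convergence, so does its integral against $\prod\kappa(u_j)$. This integral
differs from $\Phi_1$ by a bounded factor depending only on $T$ and $\eta$. This
proves pointwise convergence in (2), and it is locally uniform by (1) and Vitali's
theorem.
\end{proof}

\subsection{The zeta function near the critical line}\label{sec-near}

\begin{proof}[Proof of Theorem~\ref{th-near}]
We apply Theorem~\ref{th-main} along any sequence $T_n\to\infty$, with $d=2$,
$\mu$ the standard gaussian measure and $A_n=\sqrt{L/2}\,\mathrm{Id}$. By
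Lemma~\ref{lm-model}, for real $\xi,\xi'$ in a compact set,
$$
\Er\bigl[\wt\chi(\xi)\overline{\wt\chi(\xi')}\bigr]
=e^{-L|\xi-\xi'|^2/4}\bigl(1+O(|\xi-\xi'|)+o(1)\bigr).
$$
So $\wt\chi$ satisfies (\ref{eq-gram}), and hence {\bf W1}. Since $\chi[g](x)$ is
short, (\ref{eq-mvt}) shows that $\chi$ satisfies {\bf W1} too.

Let $\nabla_S$ be defined like $\nabla$, with $S_1$ in place of $X$. For
$|\alpha|\le6$, the polynomial $Q_\alpha=(\nabla_S^\alpha\chi)[g](x)$ is short. We
obtain $\Er[\nabla_S^\alpha\wt\chi(\xi)\,\nabla_S^\alpha\wt\chi(\xi')]$ by applying
$(\partial_\xi-\partial_{\xi''})^\alpha(\partial_{\xi'}-\partial_{\xi''})^\alpha$
to (\ref{eq-phi}) and setting $\xi''=0$. This operator commutes with
multiplication by functions of $\eta$, and it annihilates them if $\alpha\ne0$. By
Lemma~\ref{lm-model}(2) and Cauchy's inequalities, the result is
$o(e^{-L|\xi+\xi'|^2/4})$ on real compact sets when $\alpha\ne0$. Hence, uniformly
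in $x$,
$$
\|Q_0\|^2\ll1/L,\qquad\|Q_\alpha\|^2=o(1/L)\quad(\alpha\ne0).
$$
Now $\nabla=\nabla_S-i(X-S_1)$. By the binomial formula and H\"older's inequality,
{\bf W2} will follow if we show that
\begin{equation}\label{eq-twelve}
\int|X-S_1|^{12}\,d\Pr_Q\to0\qquad\text{uniformly over short }Q\ne0 .
\end{equation}

The difference $S_v-S_1$ involves only prime powers exceeding $x_v$, and the
powers of a prime $p$ contribute $O(vx_v^{1/2-\sigma}p^{-1/2}\ep_p(1))$ to it. We
apply (\ref{eq-mvt}) to $Q\,(S_v-S_1)^{15}$ and use Lemma~\ref{lm-res} with $U=1$.
This gives
$$
\int|S_v-S_1|^{30}\,d\Pr_Q\ll(vx_v^{1/2-\sigma})^{30}.
$$
Together with Theorem~\ref{th-approx}, this has two consequences. First,
$\Pr_Q[|X-S_1|>Cv^2]\ll v^{-30}$ for all $v$, so the $14$-th moment of $X-S_1$ is
bounded. Second, for fixed $v$ we have $x_v^{1/2-\sigma}\to0$ and eventually
$R_v=0$, so that $\limsup_T\sup_Q\Pr_Q[|X-S_1|>\ep]\ll e^{-v}$ for every $\ep>0$.
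As $v$ is arbitrary, this upper limit is zero. These two facts imply
(\ref{eq-twelve}).
\end{proof}

\subsection{The zeta function on the critical line}\label{sec-line}

Here $\sigma=1/2$. The difference $X-S_v$ is no longer small, so we use
Theorem~\ref{th-smoothing} directly. By Theorem~\ref{th-approx}, there is an
absolute constant $C_0\ge1$ such that
\begin{equation}\label{eq-box}
t\notin\mathcal E_v,\ \ |S_v-y|\le4v\quad\Longrightarrow\quad
X-y\in\mathcal B_v:=[-C_0v^2,C_0v]\times[-C_0v,C_0v].
\end{equation}
Put $c=1/(16C_0)$, $I(u)=\min(u^2/L,c|u|)$, $H(u)=\min(u^4/L,c|u|)$ and
$$
\Omega(y)=\frac1L\exp\Bigl(-I(y_1^+)-H\Bigl(\sqrt{y_1^-}\Bigr)-I(y_2)\Bigr).
$$
Then $\Omega(y)\ge L^{-1}e^{-|y|^2/L}$, with equality in the region of
Theorem~\ref{th-line}. The functions $I$ and $H$ increase on $[0,\infty)$, and
they are Lipschitz with constants $2c$ and $4c$. Therefore
\begin{equation}\label{eq-omega}
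\Omega(x)\ll e^{|x-y|/2}\,\Omega(y)\ \text{ for all }x,y,\qquad
\Omega(y)\le e^{v/2}\,\Omega(x)\ \text{ if }x-y\in\mathcal B_v .
\end{equation}

\begin{prop}\label{pr-line}
For every non-empty bounded Borel set $B\subset\Cr$, we have
$$
|\Pr_T[X\in B]-\nu_L(B)|\ll N(\partial B)\,\sup_B\Omega .
$$
\end{prop}

This implies Theorem~\ref{th-line}, since $N(\partial(\tau B))=o(\tau^2)$ for a
bounded Jordan-measurable set $B$.

\begin{proof}
Let $\Psi(\xi)=\exp(-\xi_1^4-\xi_2^4)$ and
$$
K(y)=\frac1{(2\pi)^2}\int_{\Rr^2}\Psi(\xi)\chi(\xi)e^{-i\xi\cdot y}\,d\xi .
$$
For each $t$ this is a real Schwartz function of $y$ with integral $1$. For each
$y$ it is a short polynomial in $t$.

For $\theta\in[-1,1]^2$, let $\Theta_{v,\theta}(y,y')$ be the inverse Fourier
transform of $\Psi(\xi)\Psi(\xi')\Phi_v(\xi,\xi',-i\theta)$. By
Lemma~\ref{lm-model}(1), we may move the contours to $|\Im\xi|=|\Im\xi'|=3$. This
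gives
\begin{equation}\label{eq-theta}
\Theta_{v,\theta}(y,y')\ll\exp(C\log^32v-3|y|-3|y'|).
\end{equation}
Since $e^{-L\eta\cdot\eta/4}=\int e^{i\eta\cdot x}\nu_L(dx)$, formula
(\ref{eq-phi}) yields
\begin{equation}\label{eq-corr}
\Er\bigl[\wt K(y)\wt K(y')e^{\theta\cdot\wt S_v}\bigr]
=\int\Theta_{v,\theta}(y-x,y'-x)\,e^{\theta\cdot x}\,\nu_L(dx).
\end{equation}

We first check (\ref{eq-hyp}). Take $y'=y$ in (\ref{eq-corr}), multiply by
$e^{-\theta\cdot y}$ and sum over $\theta=(\pm1,\pm1)$. By (\ref{eq-theta}) and
(\ref{eq-omega}),
$$
\Er\bigl[\wt K(y)^2e^{|\wt S_v-y|}\bigr]\ll e^{C\log^32v}\,\Omega(y).
$$
In particular $\|K(y)\|^2\ll\Omega(y)$. The polynomial $K(y)(S_v-y)^v$ is short,
so (\ref{eq-mvt}) and Markov's inequality give
$$
\Er_T\bigl[K(y)^2\one_{|S_v-y|>4v}\bigr]
\ll\frac{(2v)!}{(4v)^{2v}}\,e^{C\log^32v}\,\Omega(y)\ll e^{-v}\Omega(y).
$$
We combine this with Theorem~\ref{th-approx} for $Q=K(y)$ and with (\ref{eq-box}),
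and obtain
$$
\Er_T\bigl[K(y)^2\one_{X-y\notin\mathcal B_v}\bigr]\ll e^{-v}\Omega(y).
$$
This also holds for $v=0$ if we put $\mathcal B_0=\emptyset$. Now split the
expectation in (\ref{eq-hyp}) according to the least $v$ such that
$X-y\in\mathcal B_v$. By (\ref{eq-omega}), it is
$\ll\sum_{v\ge1}v^{24}e^{v/2}e^{-v}\ll1$. So Theorem~\ref{th-smoothing} applies
with a constant multiple of $\Omega$. With $W=\int_BK$ and
$\Omega_B=\sup_B\Omega$, it gives
$$
\Pr_T[X\in B]=\Er_T[W^2]+O(N(\partial B)\Omega_B).
$$

It remains to compute the main term. Let
$\delta(x)=\operatorname{dist}(x,\partial B)$. The integral of $\Theta_{1,0}$ is
$\Phi_1(0,0,0)=1$, so (\ref{eq-theta}) shows that
$$
\iint_{B\times B}\Theta_{1,0}(y-x,y'-x)\,dy\,dy'=\one_B(x)+O(e^{-2\delta(x)}).
$$
The density of $\nu_L$ at $x$ is at most $\Omega(x)\ll e^{\delta(x)/2}\Omega_B$.
Hence (\ref{eq-corr}) gives $\Er[\wt W^2]=\nu_L(B)+O(N(\partial B)\Omega_B)$.
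Finally $W$ is short, so $\Er_T[W^2]=(1+O(T^{-4/5}))\Er[\wt W^2]$. This last error
is admissible, because $\nu_L(B)\le\sup_Be^{-|z|^2/L}\le L\Omega_B$ and
$N(\partial B)\ge1$.
\end{proof}

\begin{rem}
The proof works for any $L=\log\log T+O(1)$. Cutting $[\sqrt T,T]$ into dyadic
intervals, we see that Theorem~\ref{th-line} also holds for $t$ uniform on $[0,T]$,
which is the setting of \cite{DKN}.
\end{rem}

\begin{rem}
The only property of $X$ used in this proof is Theorem~\ref{th-approx} with
$\sigma=1/2$. That property survives if $X$ is rounded to a nearest point of
$\Zr[i]$, and for the rounded variable (\ref{eq-meso}) fails at every fixed scale
$\tau$, for a suitable $B$. So the condition $\tau\to\infty$ cannot be removed
without further information about $\zeta$.
\end{rem}

\subsection{Rate of convergence and moderate deviations}\label{sec-rate}

\begin{proof}[Proof of Corollary~\ref{cor-rate}]
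Partition the plane into a grid of squares of side $\sqrt L$. A convex set meets
each square in a convex set $B'$, for which $N(\partial B')\ll\sqrt L$. We apply
Proposition~\ref{pr-line} to each piece and sum. For integers $k\ge0$ we have
$I(k\sqrt L)\ge ck$ and $H((k\sqrt L)^{1/2})\ge c\sqrt k$. So the sum of
$\sup\Omega$ over all the squares is $O(1/L)$, which proves (1).

For the half-plane $\Re z\ge V$, we align the grid with its boundary. The function
$I(u)/u$ is non-decreasing for $u>0$, so $I(V+k\sqrt L)\ge I(V)+ck$. The total
error is therefore $O(L^{-1/2}e^{-V^2/L})$. The main term is
$\gg(1+V/\sqrt L)^{-1}e^{-V^2/L}$, and (2) follows. The half-planes
$\pm\Im z\ge V$ are treated in the same way.
\end{proof}

\section*{Appendix A}

We prove Theorem~\ref{th-approx}. In this appendix $s=\sigma+it$ ranges over the
half-plane $\sigma\ge1/2$, and $Q$ is any non-zero short polynomial. Put
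$b=\ell/100$ and, with $\mu(n)$ the M\"obius function,
$$
M(s)=\sum_{n\ge1}\frac{\mu(n)}{n^s}\,w\Bigl(\frac{\log n}b\Bigr),\qquad
f(s)=\zeta(s)M(s)-1 .
$$

\begin{lemma}\label{lm-moll}
Uniformly for $\sigma\ge1/2$,
$$
\int_{T/4}^{4T}|f(\sigma+it)Q(t)|^2dt\ll\sigma\,e^{-2b(\sigma-1/2)}\,T\|Q\|^2 .
$$
\end{lemma}

\begin{proof}
We first treat $\sigma=1/2$, on the larger interval $[T/8,6T]$. For
$y=T^{\theta/2}$ with $1\le\theta\le1.1$, the approximate functional equation
\cite[Th.~4.13]{Ti} reads
$$
\zeta(\tfrac12+it)=\sum_{n\le y}n^{-1/2-it}
+\omega(t)\sum_{n\le t/2\pi y}n^{-1/2+it}+O(T^{-1/5}),\qquad|\omega(t)|=1 .
$$
We average it against $-w'(\theta)\,d\theta$. The first sum becomes
$D(t)=\sum_nw(2\ell^{-1}\log n)n^{-1/2-it}$. Since $t/2\pi\le T$, the weight in
the second sum can be written
$w(2\ell^{-1}\log n)\bigl(1-w(2\ell^{-1}\log(t/2\pi n))\bigr)$. By (\ref{eq-w}),
$$
|\zeta(\tfrac12+it)|\ll|D(t)|+\int|\kappa(u)D(t+2u/\ell)|\,du+T^{-1/5}.
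$$
For $P_u(t)=D(t+2u/\ell)M(\frac12+it)$ we have
$$
\wt P_u=\iint\kappa(u_1)\kappa(u_2)\prod_{p\le T}
\frac{1-z_pp^{-1/2-iu_2/b}}{1-z_pp^{-1/2-2i(u+u_1)/\ell}}\,du_1\,du_2 .
$$
The logarithms of the squared moduli of the factors satisfy the hypothesis of
Lemma~\ref{lm-res}, with $U=1+|u|+|u_1|+|u_2|$. By Minkowski's inequality and
(\ref{eq-w}), we get $\|P_uQ\|\ll e^{C\sqrt{|u|}}\|Q\|$. We can apply
(\ref{eq-mvt}) to $P_uQ$ with $M_1M_2\le T^{0.77}$, and
$M(\frac12+it)\ll T^{0.006}$. A second use of Minkowski's inequality gives
\begin{equation}\label{eq-half}
\int_{T/8}^{6T}|f(\tfrac12+it)Q(t)|^2dt\ll T\|Q\|^2 .
\end{equation}

The Dirichlet coefficients of $f$ vanish for $n\le e^b$. So the function
$(1-1/s)e^{b(s-1/2)}f(s)$ is holomorphic and $O_T(|s|^{1/3})$ for $\sigma\ge1/2$,
and it is the Poisson integral of its boundary values. For $\sigma>1/2$ and
$t\in[T/4,4T]$, Jensen's inequality then gives
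$$
e^{2b(\sigma-1/2)}|f(s)|^2\ll\sigma+\int_{|y|\le T/8}
\frac{\sigma-1/2}{(\sigma-1/2)^2+y^2}\,|f(\tfrac12+it+iy)|^2\,dy .
$$
The term $\sigma$ accounts for $|y|>T/8$, where
$|f(\frac12+it+iy)|^2\ll T^{0.012}|y|^{2/3}$. We conclude by applying
(\ref{eq-half}) to the translates of $Q$.
\end{proof}

\begin{lemma}[Weighted zero density]\label{lm-zeros}
Let $Z(t)$ be the sum of $\sinh(b(\beta-1/2))$ over the zeros with $\beta>1/2$ and
$|\gamma-t|\le1/\ell$. Then $\int_{T/2}^{3T}Z(t)|Q(t)|^2dt\ll T\|Q\|^2$.
\end{lemma}

\begin{proof}
We use Selberg's device from \cite{Se2}. The function $1-f^2=\zeta M(2-\zeta M)$
vanishes at the zeros of $\zeta$. Put $F=\log|1-f^2|$ and $y_0=\pi/(2b)$. The
harmonic function $\sinh(b(\sigma-1/2))\cos(by)$ is positive in the half-strip
$\sigma>1/2$, $|y|<y_0$, and it vanishes on the boundary. As $\sigma\to\infty$,
both $F$ and its gradient are $O_T(e^{-2b\sigma})$. Green's formula therefore gives
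\begin{multline*}
\frac{2\pi}b\sum\sinh(b(\beta'-\tfrac12))\cos(b(\gamma'-t))
=\int_{-y_0}^{y_0}\cos(by)F(\tfrac12+it+iy)\,dy\\
+\sum_\pm\int_{1/2}^\infty\sinh(b(\sigma-\tfrac12))F(\sigma+it\pm iy_0)\,d\sigma ,
\end{multline*}
where the sum on the left is over the zeros $\beta'+i\gamma'$ of $1-f^2$ with
$\beta'>1/2$ and $|\gamma'-t|<y_0$. The left side is $\gg Z(t)/b$. On the right we
use $F\le|f|^2$. We then multiply by $|Q(t)|^2$, integrate, and apply
Lemma~\ref{lm-moll} to translates of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-approx}]
Write $\lambda,x,S$ for $\lambda_v,x_v,S_v$. Call a zero \emph{near} if
$|\beta-1/2|\le1/\lambda$, and \emph{far} otherwise. Put
$$
Z_0(t)=\sum_{\rho\text{ near}}\frac1{1+\lambda^2(t-\gamma)^2},\qquad
Z_1(t)=\sum_{\rho\text{ far}}\frac{x^{|2\beta-1|}}{1+\lambda^2(t-\gamma)^2},
$$
and $s_1=1/2+3/\lambda+it$. We let $\mathcal E_v$ be the set of $t\in[T,2T]$ for
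which at least one of the following conditions fails:
$$
\text{(a) }Z_1(t)\le1;\qquad\text{(b) }|S'(s_1)|\le4v\lambda;\qquad
\text{(c) }|t-\gamma|\ge e^{-2v}/\ell\text{ for all }\rho .
$$

\emph{Counting the near zeros.} Let $k(z)=(e^{-z}-e^{-2z})/z^2$. We use Selberg's
identity \cite[Th.~14.20]{Ti}, which holds unconditionally. After bounding the
terms coming from the pole and from the trivial zeros, it states that for
$\sigma\ge1/2$ and $t\in[T,2T]$,
\begin{equation}\label{eq-selberg}
\frac{\zeta'}\zeta(s)=S'(s)+\lambda\sum_\rho k(\lambda(s-\rho))
+O(x^{1/2-\sigma}/T).
\end{equation}
The Hadamard product gives
$\Re\frac{\zeta'}\zeta(s_1)=\sum_\rho\Re\frac1{s_1-\rho}+O(\ell)$. Assume (a) and
(b), and put $z_\rho=\lambda(s_1-\rho)$. Comparing the two formulas, we get
$$
\sum_\rho\Re\bigl(z_\rho^{-1}-k(z_\rho)\bigr)\ll v .
$$
For a near zero we have $2\le\Re z_\rho\le4$, so its term is at least
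$|z_\rho|^{-2}\gg(1+\lambda^2(t-\gamma)^2)^{-1}$. For a far zero we have
$x^{|2\beta-1|}\ge e^2$, so (a) forces $\lambda|t-\gamma|\ge2$. The far zeros
therefore contribute $O(Z_1(t))$. We conclude that (a) and (b) imply $Z_0(t)\ll v$.
In particular they imply that only $O(v)$ zeros satisfy $\lambda|t-\gamma|\le1$,
and that all of these are near.

\emph{The approximation.} For non-real $z$ we have
$$
\int_0^\infty k(z+u)\,du=\log^+\frac1{|z|}
+O\Bigl(\frac{e^{-\Re z}+e^{-2\Re z}}{1+(\Im z)^2}\Bigr).
$$
To see this, use $k(z)=1/z+O(1)$ on the part of the path inside the square
$[-1,1]^2$, and the trivial bound elsewhere. Integrating (\ref{eq-selberg}) from
$\sigma$ to $+\infty$, we obtain
$$
\log\zeta(s)=S(s)-R_v+O\bigl(x^{1/2-\sigma}(1+Z_0(t)+Z_1(t))\bigr),\qquad
R_v=\sum_\rho\log^+\frac1{\lambda|s-\rho|}.
$$
Let $t\notin\mathcal E_v$. Then the error term is $O(vx^{1/2-\sigma})$. The sum
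$R_v$ has $O(v)$ non-zero terms, each of size $O(v)$ by (c). They all come from
near zeros, so $R_v=0$ if $\sigma\ge1/2+2/\lambda$.

\emph{The exceptional set.} If $\lambda=1/4$, there are no far zeros and $S=0$, so
(a) and (b) hold. Otherwise $b=10v\lambda$, and a far zero with $\beta>1/2$
satisfies $x^{2\beta-1}\ll e^{-8v}\sinh(b(\beta-1/2))$. The zeros with
$|\gamma-t|>T/3$ contribute $O(x\ell/T)\le1/2$ to $Z_1(t)$. By the symmetry of the
zeros about the critical line,
$$
Z_1(t)\le\frac12+Ce^{-8v}\sum_{|j|\le T\ell/2}
\frac{Z(t+j/\ell)}{1+(\lambda j/\ell)^2}.
$$
By Lemma~\ref{lm-zeros} and Markov's inequality, (a) fails on a set of
$\Pr_Q$-measure $O(ve^{-8v})$.

The powers of a prime $p$ contribute $O(p^{-1/2}\ep_p(v))$ to $S'(s_1)/\lambda$.
We apply (\ref{eq-mvt}) to $Q\,S'(s_1)^v$ and use Lemma~\ref{lm-res} with $U=v$.
This shows that (b) fails on a set of $\Pr_Q$-measure
$\ll(2v)!\,(4v)^{-2v}e^{C\sqrt v}\ll e^{-v}$.

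Finally, for either value of $\lambda$, cut $[T,2T]$ into intervals $\mathcal I$
of length between $1/(2\ell)$ and $1/\ell$. If $\mathcal I$ contains a point
satisfying (a) and (b), then only $O(v)$ ordinates lie within $1/\ell$ of
$\mathcal I$. So (c) fails on a subset of $\mathcal I$ of length
$O(ve^{-2v}/\ell)$. Since $\|Q'\|\le\ell\|Q\|$, formula (\ref{eq-mvt}) gives
$$
\sum_{\mathcal I}\sup_{\mathcal I}|Q|^2
\ll\int_T^{2T}\bigl(\ell|Q|^2+|QQ'|\bigr)\,dt\ll T\ell\|Q\|^2 .
$$
Hence the set where (a) and (b) hold but (c) fails has $\Pr_Q$-measure
$O(ve^{-2v})$. Adding the three estimates, we get $\Pr_Q[\mathcal E_v]\ll e^{-v}$.
\end{proof}

\end{document}
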